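\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar{\mathrm d}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Ground State Energy for a System of $N+M$ Fermions\\ with Attractive Zero-Range Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a gas in dimension three made of two species of fermions of equal mass, with a zero-range interaction of scattering length $\aaa<0$. For arbitrary positive densities of the two species we prove that, in the thermodynamic limit, the ground state energy density is given by the Huang--Yang formula up to an error $o(\aaa^2)$. We also determine the momentum distribution of every ground state to order $\aaa^2$, away from the Fermi surfaces. Earlier proofs of the Huang--Yang formula require a repulsive potential. In place of the repulsion we use an operator inequality, derived from spin reflection positivity, which removes the singular part of the attraction uniformly in the number of particles.
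\end{abstract}

\section{Introduction}

A system of $N$ fermions of one species and $M$ fermions of another, with equal masses and a zero-range force between different species, corresponds to the formal Hamiltonian
\begin{equation}\label{formal}
-\sum_{i=1}^N\Delta_{x_i}-\sum_{j=1}^M\Delta_{y_j}+g\sum_{i=1}^N\sum_{j=1}^M\delta(x_i-y_j),\qquad x_i,y_j\in\R^3,
\end{equation}
in units where $\hbar=2m=1$. The coupling $g$ has to be renormalised. The only parameter that survives is the scattering length $\aaa$, and wave functions are proportional to $|x_i-y_j|^{-1}-\aaa^{-1}$ near a contact. This is the standard model of an ultra-cold Fermi gas near a Feshbach resonance.

The first question about \eqref{formal} is whether the energy is bounded from below. For three bosons it is not \cite{MF}, a phenomenon known as the Thomas effect. For $N$ fermions and one different particle, Correggi, Dell'Antonio, Finco, Michelangeli and Teta \cite{CDFMT} proved stability when the mass of that particle exceeds a threshold growing with $N$. Moser and Seiringer obtained a threshold independent of $N$ \cite{MS1} and treated the $2+2$ system \cite{MS2}. The physical motivation behind these works is the gas in which both species have positive density, and for this gas the basic quantity is the equation of state.

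In the physical literature the equation of state at weak coupling goes back to Huang and Yang \cite{HY} and to Lee and Yang \cite{LY}. For two equally populated species with Fermi momentum $\kappa$, they found the energy per particle
\begin{equation}\label{HYformula}
\frac35\,\kappa^2\Big[1+\frac{10}{9\pi}\,\kappa\aaa+\frac{4(11-2\log2)}{21\pi^2}\,(\kappa\aaa)^2+\dots\Big].
\end{equation}
Unequal densities were treated in \cite{K}, and the momentum distribution in \cite{B}. For $\aaa>0$ a zero-range force binds pairs, so \eqref{HYformula} does not describe the ground state of \eqref{formal}. It should do so for $\aaa<0$, the BCS side of the resonance, where it has been compared with experiment \cite{NNCS}.

The rigorous results concern non-negative potentials, for which $\aaa>0$. The term linear in $\aaa$ was established by Lieb, Seiringer and Solovej \cite{LSS}, and by a different method in \cite{FGHP}. The quadratic term was established by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2}. The momentum distribution has been computed in the trial state of \cite{GHNS1}, see \cite{BGLL}. Positivity of the potential is essential in the lower bounds of these papers. Indeed, if the two species interact through a bounded potential with negative integral, the energy per particle is unbounded from below as $N=M\to\infty$. To our knowledge, not even the linear term in \eqref{HYformula} has been proved for an attractive gas.

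In this paper we prove \eqref{HYformula}, and its version for unequal densities, for the zero-range gas with $\aaa<0$ (Theorem \ref{thm1}). We then obtain the momentum distribution of the true ground states (Theorem \ref{thm2}).

The main obstacle is that at distances below $|\aaa|$ the interaction is as strong as the kinetic energy, however small $\aaa$ is. We split the Hamiltonian into two parts. The first involves only large momenta and is tuned exactly to the two-body threshold. We show that it is non-negative for all $N$ and $M$, by combining Lieb's spin reflection positivity \cite{L} with a Perron--Frobenius argument. This step plays the role that Dyson's lemma has in \cite{LSS}. The second part has a soft interaction, and we estimate it by completing a square, an idea used in \cite{HPR,GHNS2}. For the upper bound we dress the Fermi sea with a unitary pair excitation, as in \cite{FGHP,GHNS1}. The dressing must create the contact singularity exactly, and we control it by following the coefficient of this singularity (the ``charge'' of \cite{CDFMT}) along the unitary flow.

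The results have some limitations. Equality of the masses is needed in the lower bound. We give no rate for the error $o(\aaa^2)$. The pairing energy, which is expected to be exponentially small in $1/|\aaa|$, is below our precision.

Section \ref{sec2} defines the model and states the results. Section \ref{sec3} contains the lower bound. Section \ref{sec4} contains the upper bound and the proofs of the theorems. The Appendix explains the renormalisation and gives an estimate on lattice sums.

\medskip
We close with some notation. We write $\T$ for the three-dimensional torus of side $L$. Integrals in $x$ are over $\T$, sums over momenta run over $(2\pi/L)\mathbb Z^3$, and $\db k:=(2\pi)^{-3}\dd^3k$. For functions of $x\in\T$ with values in Fock space we set
\[
\langle\psi,\psi'\rangle_*:=L^{-3}\int\dd x\,\langle\psi(x),\psi'(x)\rangle,\qquad \|\psi\|_*^2:=\langle\psi,\psi\rangle_*.
\]
Constants $C$ may depend on the densities and on the shapes of the cut-off functions. They never depend on $\aaa$ or on the ultraviolet cut-off $\Lambda$, and they depend on $L$ only when written $C_L$. We always take $L$ large and then $\Lambda$ large. The symbol $o_L$ denotes a quantity with $\limsup_{L\to\infty}\limsup_{\Lambda\to\infty}|o_L|=0$ when all other parameters are fixed.

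\section{Main results}\label{sec2}

\subsection{The Hamiltonian $H$}

Let $a_k$ and $b_k$ be the annihilation operators of the species $\sigma=1$ and $\sigma=2$ on $\T$. For a form factor $u$ we put $a_u(x):=L^{-3/2}\sum_ku(k)e^{ikx}a_k$, and likewise for $b$. We shall constantly use
\begin{equation}\label{basic}
\|a_u(x)\|^2=L^{-3}\sum_k|u(k)|^2,\qquad \|a_u\Psi\|_*^2=L^{-3}\sum_k|u(k)|^2\|a_k\Psi\|^2 .
\end{equation}
Fix a radial $\chi\in C_0^\infty(\R^3)$ with $0\le\chi\le1$ and $\chi=1$ near the origin, and let $w(k):=\chi(k/\Lambda)$. For $\aaa<0$ set $\la:=8\pi|\aaa|$ and
\begin{equation}\label{H}
H:=\sum_kk^2(a_k^*a_k+b_k^*b_k)-U\int\dd x\,\Phi(x)^*\Phi(x),\qquad\Phi(x):=b_w(x)a_w(x),
\end{equation}
\begin{equation}\label{U}
\frac1U:=\frac1\la+\int\db k\,\frac{w(k)^4}{2k^2}.
\end{equation}
With this choice the scattering length equals $\aaa$ for every $\Lambda$, and $U\to0$ as $\Lambda\to\infty$. The zero-range model is obtained by removing the cut-off at fixed $L$, $N$, $M$ (see the Appendix).

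Fix $\rho_1,\rho_2>0$ and particle numbers with $N/L^3\to\rho_1$ and $M/L^3\to\rho_2$. Let $E$ be the lowest eigenvalue of $H$ with these particle numbers, and define
\begin{equation}
e_-(\aaa):=\liminf_{L\to\infty}\liminf_{\Lambda\to\infty}\frac{E}{L^3},\qquad
e_+(\aaa):=\limsup_{L\to\infty}\limsup_{\Lambda\to\infty}\frac{E}{L^3}.
\end{equation}
Our results hold for both quantities, so we do not need the existence of the limits.

\subsection{Energy and momentum distribution}

Let $\kappa_\sigma:=(6\pi^2\rho_\sigma)^{1/3}$ be the Fermi momenta and $e_0:=\frac35(\kappa_1^2\rho_1+\kappa_2^2\rho_2)$ the energy density of the free gas. We parametrise a collision $(p',q')\to(p,q)$ by $(p',q',k)$, and we write
\[
p=\tfrac12(p'+q')+k,\qquad q=\tfrac12(p'+q')-k,\qquad \EE:=p^2+q^2-p'^2-q'^2 .
\]
The collisions allowed by the Pauli principle form the set
\[
\PP:=\{|p'|<\kappa_1,\ |q'|<\kappa_2,\ |p|>\kappa_1,\ |q|>\kappa_2\},
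\]
which we equip with the measure $\db p'\,\db q'\,\db k$. Define
\begin{equation}\label{F}
F:=\int_{|p'|<\kappa_1}\db p'\int_{|q'|<\kappa_2}\db q'\int\db k\,\Big(\frac1{2k^2}-\frac{\mathbf 1_\PP}{\EE}\Big).
\end{equation}
The integral converges absolutely. Indeed $\EE=2k^2-\frac12(p'-q')^2$, so the integrand is $\OO(|k|^{-4})$ at infinity, and $\EE\ge(p^2-\kappa_1^2)+(\kappa_1^2-p'^2)$ on $\PP$.

\begin{theorem}[Huang--Yang formula for $\aaa<0$]\label{thm1}
For all $\rho_1,\rho_2>0$, as $\aaa\to0^-$,
\begin{equation}\label{main}
e_\pm(\aaa)=e_0+8\pi\aaa\,\rho_1\rho_2+(8\pi\aaa)^2F+o(\aaa^2).
\end{equation}
\end{theorem}

By scaling, this is also the low density limit at fixed $\aaa<0$ and fixed ratio $\rho_1/\rho_2$. For $\rho_1=\rho_2$ the classical evaluation of \eqref{F} \cite{HY,LY} turns \eqref{main} into \eqref{HYformula}.

For a normalised state $\Psi$, let $\nu(k):=\langle\Psi,a_k^*a_k\Psi\rangle$ if $|k|>\kappa_1$, and $\nu(k):=1-\langle\Psi,a_k^*a_k\Psi\rangle$ otherwise. Thus $\nu$ counts particles and holes of the first species.

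\begin{theorem}[Momentum distribution]\label{thm2}
Let $f\in C_0^\infty(\R^3)$ be real and vanish near the sphere $|k|=\kappa_1$. For any choice of normalised ground states $\Psi$ of $H$,
\begin{equation}
\lim_{\aaa\to0^-}\limsup_{L\to\infty}\limsup_{\Lambda\to\infty}\bigg|\frac{1}{(8\pi\aaa)^2L^3}\sum_kf(k)\nu(k)-\int_\PP\frac{f(p)+f(p')}{\EE^2}\bigg|=0 .
\end{equation}
The same holds for the second species, with $(q,q')$ in place of $(p,p')$.
\end{theorem}

This is the distribution predicted by second order perturbation theory \cite{B}. For large $|p|$ it behaves as $(4\pi\aaa)^2\rho_1\rho_2|p|^{-4}$, in agreement with Tan's relations \cite{T}.

In the proofs, $\FF_1$ and $\FF_2$ are sets of $N$ and $M$ lattice momenta of smallest modulus, and $\Omega$ is the corresponding Slater determinant. The set $\FF_\sigma$ differs from the ball $|k|<\kappa_\sigma$ only in a shell whose width vanishes as $L\to\infty$. All states $\Psi$ are normalised and have particle numbers $N$ and $M$.

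\section{Estimate from below of $H$}\label{sec3}

Let $\mu:=\kappa_1^2+\kappa_2^2+1$ and let $K$ be a large parameter, independent of $\aaa$. Put $\theta(k):=\vartheta(k/K)$, where $\vartheta$ is smooth and radial, $0\le\vartheta\le1$, $\vartheta=0$ for $|k|\le1$ and $\vartheta=1$ for $|k|\ge2$. We introduce
\begin{equation}
\begin{gathered}
h(k):=(1-\theta(k)^2)k^2+\mu\,\theta(k)^2,\qquad \Theta(p,q):=1-\theta(p)\theta(q),\\
\EE_K:=h(p)+h(q)-p'^2-q'^2 .
\end{gathered}
\end{equation}
For $j=(k,\sigma)$ let $e_j=e_\sigma(k):=|h(k)-\kappa_\sigma^2|$. Note that $h(k)=k^2$ for $|k|\le K$, and $e_\sigma(k)\ge1$ for $|k|\ge K$.

Let $c_{k,1}:=a_k$ for $k\notin\FF_1$ and $c_{k,1}:=a_k^*$ for $k\in\FF_1$, and define $c_{k,2}$ from $b_k$ in the same way. The operators $c_j$ annihilate $\Omega$. We measure the excitation energy by
\begin{equation}
\HH_0:=\sum_je_jc_j^*c_j,\qquad \eps(\Psi):=L^{-3}\langle\Psi,\HH_0\Psi\rangle+L^{-1}.
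\end{equation}

For $0<\delta<\frac12$ choose smooth functions $0\le\zeta_\sigma\le1$ that vanish near the sphere $|k|=\kappa_\sigma$ and equal $1$ where $e_\sigma\ge\delta$. The function
\[
W:=\mathbf 1_\PP\,\Theta(p,q)\,\zeta_1(p)\zeta_2(q)\zeta_1(p')\zeta_2(q')
\]
is smooth and compactly supported in $(p',q',k)$. We set
\begin{equation}
Z^*:=L^{-3}\sum_{p+q=p'+q'}\frac{W}{\EE_K}\,a_p^*b_q^*b_{q'}a_{p'},\qquad T_j:=[c_j,Z^*].
\end{equation}
The operator $Z^*$ is quartic in the $c^*$'s, and $T_j$ is cubic in them. Finally we define $U_K$ and the reduced coupling $\gamma$ by
\begin{equation}\label{gamma}
\frac1{U_K}:=L^{-3}\sum_k\frac{w^4\theta^2}{2(k^2-\mu)},\qquad \frac1\gamma:=\frac1U-\frac1{U_K}.
\end{equation}
By Lemma \ref{poisson},
\begin{equation}\label{gamma2}
\frac1\gamma=\frac1\la+I_K+o_L,\qquad I_K:=\int\db k\,\Big(\frac1{2k^2}-\frac{\theta^2}{2(k^2-\mu)}\Big).
\end{equation}
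For small $\la$ we therefore have $\gamma>0$ and $\gamma=\la-I_K\la^2+\OO_K(\la^3)+o_L$. The following estimate is the core of the lower bound.

\begin{proposition}[Lower bound]\label{lower}
Let $K$ be large and $\la$ small, depending on $K$. If
\begin{equation}\label{hyp}
L^{-3}\langle\Psi,H\Psi\rangle\le e_0-\la\rho_1\rho_2+(F+1)\la^2,
\end{equation}
then $\eps(\Psi)\le C_K\la^2$ and, uniformly in $\Psi$,
\begin{multline}\label{lowerb}
L^{-3}\langle\Psi,H\Psi\rangle\ge e_0-\la\rho_1\rho_2+\la^2\big(F-CK^{-1}-C_K\delta^{1/2}-C_{K,\delta}\la^{1/3}\big)\\
+L^{-3}\sum_je_j\|(c_j-\gamma T_j)\Psi\|^2+o_L .
\end{multline}
\end{proposition}

We prove it at the end of the section, after five lemmas. The first one says that fermions of equal mass do not bind as long as a single pair does not.

\begin{lemma}[Positivity up to the two-body threshold]\label{pos}
Let $v$ and $t\ge0$ be real even functions on the momentum lattice, with $v$ finitely supported and $t>0$ on $\supp v$. If $G\ge0$ and $GL^{-3}\sum_{k\in\supp v}v^4/(2t)\le1$, then on the whole Fock space
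\[
\sum_kt(k)(a_k^*a_k+b_k^*b_k)-G\int\dd x\,a_v(x)^*a_v(x)\,b_v(x)^*b_v(x)\ge0 .
\]
\end{lemma}

\begin{proof}
Modes outside $\supp v$ only add a non-negative term, and we discard them. The Fock space of one species is then finite dimensional. Since $v$ and $t$ are real and even, the operators $\mathsf T:=\sum t(k)a_k^*a_k$ and $n_x:=a_v(x)^*a_v(x)$ are real symmetric matrices in an occupation basis built from real orbitals. Following \cite{L}, we identify a vector in the tensor product of the two Fock spaces with a matrix $X$. The operator in the statement becomes
\[
\mathcal L X=\mathsf TX+X\mathsf T-G\int\dd x\,n_xXn_x .
\]
The maps $X\mapsto e^{-s\mathsf T}Xe^{-s\mathsf T}$ and $X\mapsto n_xXn_x$ preserve positive semidefinite matrices. By the Trotter formula, so does $e^{-s\mathcal L}$ for $s\ge0$.

Let $\varphi:=v^2/(2t)$ and let $S:=\prod_k\varphi(k)^{a_k^*a_k}$, a strictly positive matrix. It satisfies $a_kS=\varphi(k)Sa_k$ and $Sa_k^*=\varphi(k)a_k^*S$. Hence
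\[
\mathsf TS+S\mathsf T=\sum_k2t(k)\varphi(k)\,a_k^*Sa_k=\sum_kv(k)^2a_k^*Sa_k .
\]
With $m:=L^{-3}\sum v^2\varphi$, the anticommutation relations give
\[
a_v(x)Sa_v(x)^*=a_v(x)a_{\varphi v}(x)^*S=mS-a_{\varphi v}(x)^*S\,a_{\varphi v}(x)\le mS .
\]
Therefore
\[
\int\dd x\,n_xSn_x\le m\int\dd x\,a_v(x)^*Sa_v(x)=m\sum_kv(k)^2a_k^*Sa_k .
\]
Since $Gm\le1$, the matrix $\mathcal LS$ is positive semidefinite. It follows that $S-e^{-s\mathcal L}S=\int_0^s\dd s'\,e^{-s'\mathcal L}\mathcal LS\ge0$.

Every Hermitian $X$ satisfies $\pm X\le cS$ for some $c$, and then $\pm e^{-s\mathcal L}X\le cS$ for all $s\ge0$. So the semigroup $e^{-s\mathcal L}$ is bounded, and the self-adjoint operator $\mathcal L$ has no negative eigenvalue.
\end{proof}

Let $D(x):=b_{w\theta}(x)a_{w\theta}(x)$ and $V:=\Phi-D$. For large $\Lambda$ we have $w=1$ on $\supp(1-\theta)$, so that
\begin{equation}\label{V}
V=b_{1-\theta}\,a_w+b_{w\theta}\,a_{1-\theta}.
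\end{equation}

\begin{lemma}[Reduction to a soft interaction]\label{soft}
If $\gamma>0$, then
\[
H\ge\sum_kh(k)(a_k^*a_k+b_k^*b_k)-\gamma\int\dd x\,V(x)^*V(x).
\]
\end{lemma}

\begin{proof}
Since $U^{-1}=U_K^{-1}+\gamma^{-1}$, the Cauchy--Schwarz inequality gives $U\Phi^*\Phi\le U_KD^*D+\gamma V^*V$. Now apply Lemma \ref{pos} with $v=w\theta$, $t=k^2-h=\theta^2(k^2-\mu)$ and $G=U_K$. Its hypothesis holds with equality by \eqref{gamma}.
\end{proof}

By an \emph{annihilation field} we mean an operator $L^{-3/2}\sum_ku(k)e^{\pm ikx}c_{k,\sigma}$ with $|u|\le1$. We call it \emph{soft} if $u$ is supported in $|k|\le2K$. A soft field has norm at most $C_K$.

\begin{lemma}[Products of annihilation fields]\label{prod}
Let $d_1,\dots,d_n$, $n\le4$, be annihilation fields, all soft except possibly $d_1$. With $\eps=\eps(\Psi)$,
\[
\|d_1\cdots d_n\Psi\|_*\le C_K\cdot\begin{cases}\eps^{1/4}+\eps^{1/2},&n=1,\\ \eps^{1/3}+\eps^{1/2},&n=2,\\ \eps^{1/2},&n=3,4.\end{cases}
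\]
\end{lemma}

\begin{proof}
If $\eps\ge1$ let $J=0$. Otherwise choose the integer $J\ge0$ with $2^{-J}\le\eps^{1/2}<2^{1-J}$. Split each field as $d=\sum_{i=0}^{J+1}d^{(i)}$, where $d^{(0)}$ contains the modes with $e_\sigma>\frac12$, $d^{(i)}$ those with $2^{-i-1}<e_\sigma\le2^{-i}$ for $1\le i\le J$, and $d^{(J+1)}$ the remaining ones.

For $s\le\frac12$ there are at most $C(s+L^{-1})L^3$ modes with $e_\sigma\le s$. Since $\eps\ge L^{-1}$, \eqref{basic} gives
\[
\Big\|\sum_{l\ge i}d^{(l)}(x)\Big\|\le C2^{-i/2}\quad(1\le i\le J+1),\qquad \|d^{(i)}\Psi\|_*\le C2^{i/2}\eps^{1/2}\quad(0\le i\le J).
\]

Expand the product. Group the terms according to the smallest index $i$ that occurs, and to the first factor that carries it. If $i\le J$, anticommute this factor to the right and estimate the others in norm. This is possible also for $i=0$, because $d_1^{(0)}$, when present, is the selected factor. Each group contributes at most $C_K2^{-(n-2)i/2}\eps^{1/2}$. The term with all indices equal to $J+1$ contributes at most $C2^{-nJ/2}$. Summing over $i$ gives the claim. For $n=2$ and $\eps<1$ we use $\eps^{1/2}(1+|\log\eps|)\le C\eps^{1/3}$.
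\end{proof}

\begin{lemma}[Norms of $T_j\Psi$]\label{TT}
Let $\phi$ be a real function, smooth on a neighbourhood of $\supp\zeta_1$. Then
\[
L^{-3}\sum_k\phi(k)^2\|T_{k,1}\Psi\|^2=\int_\PP\big(\phi(p)^2+\phi(p')^2\big)\frac{W^2}{\EE_K^2}+\OO_{K,\delta,\phi}\big(\eps(\Psi)^{1/2}\big)+o_L,
\]
and similarly for the second species.
\end{lemma}

\begin{proof}
By Plancherel's identity, the part of the sum with $k\notin\FF_1$ equals $\|T\Psi\|_*^2$, where
\[
T(x):=L^{-3/2}\sum_{p\notin\FF_1}\phi(p)e^{ipx}T_{p,1}=L^{-9/2}\sum_{q,p',q'}\phi(p)\frac W{\EE_K}\,e^{i(p'+q'-q)x}\,b_q^*b_{q'}a_{p'} .
\]
The kernel is smooth, independent of $L$ and $\Lambda$, and compactly supported away from the Fermi spheres. Write it as a Fourier integral multiplied by a fixed cut-off in each variable. Then $T(x)$ is an absolutely convergent superposition of products of three bounded fields in the $c^*$'s, all supported where $e_\sigma$ is bounded below by a positive constant.

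Put $T(x)^*T(x)$ in normal order with respect to $\Omega$. The constant term is $\|T(x)\Omega\|^2$. Every other term is a product of bounded operators ending in an annihilation field $d$ with $\|d\Psi\|_*\le C_{K,\delta}\,\eps(\Psi)^{1/2}$.

The part with $k\in\FF_1$ is treated in the same way, with $e^{-ikx}$ in place of $e^{ikx}$. Since $T_j\Omega=c_jZ^*\Omega$, the constant terms add up to a Riemann sum for the stated integral.
\end{proof}

\begin{lemma}[Removal of the scale $K$]\label{Klim}
For large $K$,
\[
I_K\rho_1\rho_2-\int_\PP\frac{\Theta^2}{\EE_K}\ge F-\frac CK,\qquad \int_{\PP\cap\{|k|>K/2\}}\frac{\Theta^2}{\EE_K^2}\le\frac CK .
\]
\end{lemma}

\begin{proof}
Fix $p'$ and $q'$ in the Fermi balls and let $\omega:=1-\theta^2$. For the first inequality we must bound from below the integral over $k$ of
\begin{equation}\label{diff}
\mathbf 1_\PP\Big(\frac1\EE-\frac{\Theta^2}{\EE_K}\Big)-\frac{\theta(k)^2}{2(k^2-\mu)} .
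\end{equation}
This expression vanishes for $|k|\le K/2$. For $|k|>K/2$ it equals $\omega(k)/(2k^2)-\Theta^2/\EE_K+\OO(|k|^{-4})$, and the first two terms vanish for $|k|\ge3K$.

In the region $K/2<|k|<3K$ we use
\[
\Theta=\tfrac12\big(\omega(p)+\omega(q)\big)+\tfrac12\big(\theta(p)-\theta(-q)\big)^2,\qquad|\theta(p)-\theta(-q)|\le C/K,
\]
\[
\EE_K\ge\omega(p)(p^2-\mu)+\omega(q)(q^2-\mu)+1 .
\]
Here $p^2-\mu$ and $q^2-\mu$ are of order $K^2$. These relations give $\Theta/\EE_K\le CK^{-2}$, which proves the second inequality. Expanding $\Theta^2$ and applying the Cauchy--Schwarz inequality to the leading term, they also give
\[
\frac{\Theta^2}{\EE_K}\le\frac14\Big(\frac{\omega(p)}{p^2-\mu}+\frac{\omega(q)}{q^2-\mu}\Big)+\frac C{K^4}\le\frac{\omega(k)}{2k^2}+\frac C{K^4}.
\]
The last step is Taylor's formula. The linear terms cancel because $p$ and $-q$ equal $k\pm\frac12(p'+q')$. Thus \eqref{diff} is at least $-C|k|^{-4}$ for $|k|>K/2$, and the first inequality follows.
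\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
We start from Lemma \ref{soft} and write $\eps=\eps(\Psi)$. In a state with particle numbers $N$ and $M$, the numbers of particles outside $\FF_\sigma$ and of holes in $\FF_\sigma$ coincide. Hence the kinetic term contributes $e_0+\eps+o_L$ per unit volume.

Let $a_-$ be the field with form factor $\mathbf 1_{\FF_1}$ and $a_{+,u}$ the field with form factor $u(1-\mathbf 1_{\FF_1})$, and similarly for $b$. Then $a_{+,u}$, $b_{+,u}$, $a_-^*$ and $b_-^*$ are annihilation fields. By \eqref{V}, $V=X_0+X_1+X_2$ with
\[
X_0=b_-a_-,\qquad X_1=b_-a_{+,w}+b_{+,w}a_-,\qquad X_2=b_{+,1-\theta}\,a_{+,w}+b_{+,w\theta}\,a_{+,1-\theta}.
\]
We put $V^*V$ in normal order, using $a_-^*a_-=N/L^3-a_-a_-^*$ and $\int\dd x\,a_-^*a_{+,w}=0$, together with the analogous identities for $b$. With $Q:=\int\dd x\,X_0^*X_2$, the result is
\begin{multline}\label{order}
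\int\dd x\,V^*V=\frac{NM}{L^3}+\frac M{L^3}\int\dd x\,(a_{+,w}^*a_{+,w}-a_-a_-^*)\\
+\frac N{L^3}\int\dd x\,(b_{+,w}^*b_{+,w}-b_-b_-^*)+Q+Q^*+\mathcal R .
\end{multline}
The two quadratic terms are non-positive, again because particles and holes are equally numerous and $w\le1$.

The remainder $\mathcal R$ is a finite sum of terms $\pm\int(d_1d_2)^*d_3d_4$ and $\pm\int d_1^*d_2d_3d_4$, and their adjoints. In each group of annihilation fields at most one is not soft, and the same is true of the four fields in $Q$. Lemma \ref{prod} gives
\begin{equation}\label{RQ}
|\langle\Psi,\mathcal R\Psi\rangle|\le C_KL^3(\eps^{2/3}+\eps),\qquad|\langle\Psi,Q\Psi\rangle|\le C_KL^3\eps^{1/2}.
\end{equation}
Consequently
\[
L^{-3}\langle\Psi,H\Psi\rangle\ge e_0-\gamma\rho_1\rho_2+\eps-C_K\gamma(\eps^{1/2}+\eps)+o_L .
\]
Comparing with \eqref{hyp} and using \eqref{gamma2}, we find $\eps\le C_K\la^2$. The contribution of $\gamma\mathcal R$ to the energy density is then $\OO_K(\la^{7/3})$.

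Let $Q_\delta$ be obtained from $Q$ by inserting $\zeta_\sigma$ in each of the four fields. The difference $Q-Q_\delta$ is a sum of terms in which one field is supported where $e_\sigma\le\delta$. That field has norm at most $C(\delta+L^{-1})^{1/2}$, and Lemma \ref{prod} applies to the other three. Therefore
\[
\gamma L^{-3}|\langle\Psi,(Q-Q_\delta)\Psi\rangle|\le C_K\delta^{1/2}\la^2+o_L .
\]

On the support of $W$, the sum of the four excitation energies equals $\EE_K$. Hence $Q_\delta^*=[\HH_0,Z^*]=\sum_je_jc_j^*T_j$, and
\[
\HH_0-\gamma(Q_\delta+Q_\delta^*)=\sum_je_j(c_j-\gamma T_j)^*(c_j-\gamma T_j)-\gamma^2\sum_je_jT_j^*T_j .
\]
Lemma \ref{TT} with $\phi=e_\sigma^{1/2}$, summed over $\sigma$, gives
\[
L^{-3}\sum_je_j\|T_j\Psi\|^2\le\int_\PP\frac{\Theta^2}{\EE_K}+C_{K,\delta}\la+o_L .
\]
Finally $-\gamma\rho_1\rho_2=-\la\rho_1\rho_2+\la^2I_K\rho_1\rho_2+\OO_K(\la^3)+o_L$. Collecting the terms and applying Lemma \ref{Klim}, we obtain \eqref{lowerb}.
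\end{proof}

\section{Estimate from above of $H$}\label{sec4}

A trial state must have the $k^{-2}$ tail of the contact singularity with exactly the right coefficient, since any mismatch costs an energy that diverges with $\Lambda$. We construct such a state by a unitary rotation of $\Omega$.

Fix $0<\delta<1$. In this section constants may depend on $\delta$. Choose smooth radial functions with values in $[0,1]$ such that
\begin{itemize}
\item $\eta_\sigma=1$ for $|k|\le\kappa_\sigma+\delta/5$ and $\eta_\sigma=0$ for $|k|\ge\kappa_\sigma+2\delta/5$;
\item $\tilde\eta_\sigma=1$ on $\supp\eta_\sigma$ and $\tilde\eta_\sigma=0$ for $|k|\ge\kappa_\sigma+3\delta/5$;
\item $\tau_\sigma=1$ for $|k|\ge\kappa_\sigma+\delta$ and $\tau_\sigma=0$ outside $\CC_\sigma:=\{|k|\ge\kappa_\sigma+4\delta/5\}$.
\end{itemize}
We omit the index $\sigma$ on the form factor of a field, and we abbreviate $\tau_{12}:=\tau_1(p)\tau_2(q)$. For a function $J(p',q')$ let
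\[
Y_J(x):=L^{-3}\sum_{p',q'}J(p',q')\,\eta_1(p')\eta_2(q')\,e^{i(p'+q')x}\,b_{q'}a_{p'},\qquad Y:=b_\eta a_\eta .
\]
We now split $\Phi$ at the Fermi surface, and redefine $D:=b_{w\tau}a_{w\tau}$ and
\begin{equation}\label{V2}
V:=\Phi-D=b_{1-\tau}\,a_w+b_{w\tau}\,a_{1-\tau}.
\end{equation}
The generator of the rotation is $A:=\la(B^*-B)$, where
\begin{equation}
B^*:=L^{-3}\sum_{p+q=p'+q'}z\,a_p^*b_q^*b_{q'}a_{p'},\qquad z:=\frac{w(p)w(q)\,\tau_{12}\,\eta_1(p')\eta_2(q')}{\EE}.
\end{equation}
On the support of $z$ we have $\EE\ge C^{-1}(1+p^2)$. The commutator of the kinetic energy with $B^*$ is $\int\dd x\,D^*Y$. We set $\Psi_s:=e^{sA}\Omega$ for $0\le s\le1$. These states involve finitely many modes.

\begin{proposition}[Upper bound]\label{upper}
Let $F_\delta$ be given by \eqref{F} with $\mathbf 1_\PP$ replaced by $\tau_{12}(2-\tau_{12})$. For $\la\le1$,
\[
L^{-3}\langle\Psi_1,H\Psi_1\rangle=e_0-\la\rho_1\rho_2+\la^2F_\delta+\OO(\la^3)+o_L .
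\]
\end{proposition}

Let $\mathcal N$ be the total number of particles with momenta in the sets $\CC_\sigma$, and put $n(\Psi):=L^{-3}\langle\Psi,\mathcal N\Psi\rangle$. We call $J$ \emph{regular} if all its derivatives are bounded near $\supp\eta_1\times\supp\eta_2$, uniformly in $L$ and $\Lambda$. We call a function $\psi(x)$ \emph{slow} if its Fourier modes have modulus at most $\kappa_1+\kappa_2+1$. In particular $Y(x)\Psi$ is slow.

\begin{lemma}[Commutators with $B$]\label{comm}
Let $J$ be regular and let $\Gamma=b_{u_2}a_{u_1}$, where each $u_\sigma$ is one of $w$, $w\tau_\sigma$, $1-\tau_\sigma$. With $n=n(\Psi)$, the following hold.
\begin{enumerate}
\item[(i)] $|\langle\Psi,B\Psi\rangle|\le CL^3n^{1/2}$, $\|Y_J(x)\|\le C$, $[Y_J,B^*]=0$ and $\|[Y_J,B]\Psi\|_*\le Cn^{1/2}$.
\item[(ii)] $[\Gamma(x),B^*]=Y_{\Pi_\Gamma}(x)-R_\Gamma(x)$, where
\[
\Pi_\Gamma(p',q'):=L^{-3}\sum_p\frac{u_1(p)u_2(q)w(p)w(q)\,\tau_{12}}{\EE},\qquad q=p'+q'-p,
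\]
and $\|R_\Gamma\Psi\|_*\le C$, $|\langle Y\Psi,R_\Gamma\Psi\rangle_*|\le Cn^{1/2}$.
\item[(iii)] $\|[\Gamma,B]\Psi\|_*\le C_L$, and $|\langle[\Gamma,B]\Psi,\psi\rangle_*|\le Cn^{1/2}\|\psi\|_*$ for every slow $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $z$ as a function of $(p,p',q')$. It is smooth and compactly supported in $(p',q')$, and its derivatives in these variables are $\OO((1+p^2)^{-1})$, uniformly in $\Lambda$. Fourier transformation in $(p',q')$ gives
\[
z=\tilde\eta_1(p')\tilde\eta_2(q')\int_{\R^6}\dd y\,e^{i(p'y_1+q'y_2)}\,\overline{g_y(p)},\qquad|g_y(p)|\le\frac{C\,\mathbf 1_{\CC_1}(p)}{(1+|y|)^7(1+p^2)} .
\]
Let $Y^y(x):=b_{\tilde\eta}(x+y_2)a_{\tilde\eta}(x+y_1)$, and let $b_\CC$ be the field whose form factor is the indicator of $\CC_2\cap\supp w$. Then
\begin{equation}\label{rep}
B=\int\dd x'\int_{\R^6}\dd y\;Y^y(x')^*\,b_\CC(x')\,a_{g_y}(x').
\end{equation}
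By \eqref{basic}, $\|Y^y(x)\|\le C$ and $\|b_\CC\Psi\|_*\le n^{1/2}$. Moreover $\|a_{g_y}(x)\|$ and $n^{-1/2}\|a_{g_y}\Psi\|_*$ are at most $C(1+|y|)^{-7}$.

(i) The first bound follows from \eqref{rep}. The operator $Y_J(x)$ is a superposition of the $Y^y(x)$ with a weight bounded in $L^1(\R^6)$, so it is bounded. It commutes with $B^*$, because $\supp\tilde\eta_\sigma$ and $\CC_\sigma$ are disjoint. The anticommutator of two fields with form factors in $C_0^\infty$ is the periodisation of a Schwartz function of the difference of the positions. Hence $\|[Y_J(x),Y^y(x')^*]\|$ is bounded by a function of $x-x'$ whose $L^1(\T)$ norm is bounded uniformly in $y$ and $L$. The last estimate now follows from \eqref{rep} and Young's inequality.

(ii) We use the identity
\begin{equation}\label{pair}
[b_{q_1}a_{p_1},a_p^*b_q^*]=\delta_{pp_1}\delta_{qq_1}-\delta_{qq_1}a_p^*a_{p_1}-\delta_{pp_1}b_q^*b_{q_1}.
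\end{equation}
The first term gives $Y_{\Pi_\Gamma}$. The second contributes to $R_\Gamma$ the operator
\[
\int_{\R^6}\dd y\;a_{g'_y}(x)^*\,Y^y(x)\,a_{u_1}(x),
\]
where $g'_y$ is defined like $g_y$ from the kernel $u_2(q)z$, and obeys the same bound. The third term is analogous, with the species exchanged. Since $\|a_{u_1}\Psi\|_*^2\le N/L^3$, we get $\|R_\Gamma\Psi\|_*\le C$. For the scalar product with $Y\Psi$, move $a_{g'_y}(x)^*$ to the left entry. There $a_{g'_y}(x)$ commutes with $Y(x)$ and acts on $\Psi$, which gives the factor $n^{1/2}$.

(iii) In \eqref{rep}, only $Y^y(x')^*$ fails to commute with $\Gamma(x)$. By \eqref{pair}, $[\Gamma(x),Y^y(x')^*]$ is a bounded number plus bounded operators times $a_{u_1}(x)$ or $b_{u_2}(x)$. This and \eqref{basic} give the first bound.

In every term of the commutator, at least one momentum of $\Gamma$ lies in $\supp\tilde\eta_\sigma$. In the scalar product with a slow function, the sum of the two momenta of $\Gamma$ is bounded as well. We may therefore multiply $u_1$ and $u_2$ by a fixed cut-off in $C_0^\infty$ without changing the scalar product. The argument used in (i) then applies.
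\end{proof}

\begin{lemma}[The two-body sums]\label{two}
The functions $J:=\int\db k\,w^4/(2k^2)-\Pi_\Phi$ and $\Pi_V$ are regular, where $\Pi_V$ is the sum of the contributions of the two terms in \eqref{V2}. Uniformly on $\supp\eta_1\times\supp\eta_2$,
\[
J=\int\db k\,\Big(\frac1{2k^2}-\frac{\tau_{12}}\EE\Big)+o_L,\qquad\Pi_V=\int\db k\,\frac{\tau_{12}(1-\tau_{12})}\EE+o_L .
\]
\end{lemma}

\begin{proof}
Lemma \ref{poisson} applies to the summands and to their derivatives in $(p',q')$, uniformly in $\Lambda$. So we may replace the sums by integrals. For $\Pi_V$ the domain of integration is bounded, and the claim follows.

For $J$, use $k$ as the integration variable. The product $w(p)^2w(q)^2$ is even in $p'+q'$. It therefore differs from $w(k)^4$ by a function supported in $|k|\le C\Lambda$ which is $\OO(\Lambda^{-2})$, together with its derivatives in $(p',q')$. Since $\EE=2k^2-\frac12(p'-q')^2$, the integrand of $J$ and its derivatives are $\OO(|k|^{-4})$ at infinity, uniformly in $\Lambda$. Dominated convergence concludes the proof.
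\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Throughout the proof, errors in identities between functions of $x$ are measured in $\|\cdot\|_*$.

\emph{Excitations.} We have $[\mathcal N,B^*]=2B^*$ and $n(\Omega)=0$. Lemma \ref{comm}(i) gives $\frac{\dd}{\dd s}n(\Psi_s)\le C\la\,n(\Psi_s)^{1/2}$, so that
\begin{equation}\label{n}
n(\Psi_s)\le C\la^2 .
\end{equation}
For regular $J'$ it follows that $[Y_{J'},A]\Psi_s=\OO(\la^2)$. By Duhamel's formula,
\begin{equation}\label{Ys}
Y_{J'}(x)\Psi_s=e^{(s-s')A}\,Y_{J'}(x)\Psi_{s'}+\OO(\la^2),\qquad0\le s'\le s\le1 .
\end{equation}
Taking $s'=0$ and writing $[J']:=L^{-6}\sum_{\FF_1\times\FF_2}J'$, we obtain
\begin{equation}\label{YY}
\langle Y\Psi_s,Y_{J'}\Psi_s\rangle_*=[J']+\OO(\la^2).
\end{equation}
Note that $[1]=\rho_1\rho_2+o_L$.

\emph{The charge.} Let $\xi(x):=U\Phi(x)$. By \eqref{U} and the definition of $J$,
\begin{equation}\label{ren}
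U^{-1}Y-Y_{\Pi_\Phi}=\la^{-1}Y+Y_J .
\end{equation}
Together with Lemma \ref{comm}(ii) and (iii), this shows that $[\xi(x),A]\Psi_s=\la Y(x)\Psi_s+\OO_L(U)$. Also $\xi(x)\Omega=\OO(U)$. Duhamel's formula gives
\[
\xi(x)\Psi_s=\psi_s(x)+\OO_L(U),\qquad\psi_s(x):=\la\int_0^s\dd s'\,e^{(s-s')A}\,Y(x)\Psi_{s'} .
\]
The function $\psi_s$ is slow, and by \eqref{Ys}
\begin{equation}\label{charge}
\psi_s(x)=s\la\,Y(x)\Psi_s+\OO(\la^3).
\end{equation}

\emph{The soft part.} By \eqref{V2} and \eqref{basic}, $\|V\Psi_s\|_*\le C$. Since $A^*=-A$,
\[
\frac{\dd}{\dd s}\langle V\Psi_s,Y\Psi_s\rangle_*=\la\big\langle(Y_{\Pi_V}-R_V-[V,B])\Psi_s,Y\Psi_s\big\rangle_*+\big\langle V\Psi_s,[Y,A]\Psi_s\big\rangle_* .
\]
By Lemma \ref{comm}, \eqref{n} and \eqref{YY}, the right side equals $\la[\Pi_V]+\OO(\la^2)$. At $s=0$ the scalar product equals $[1]$. Hence
\begin{equation}\label{VY}
\langle V\Psi_s,Y\Psi_s\rangle_*=[1]+s\la[\Pi_V]+\OO(\la^2).
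\end{equation}

\emph{The energy.} Let $e(s):=L^{-3}\langle\Psi_s,H\Psi_s\rangle$. Then $e(0)=e_0+o_L$ and $e'(s)=2\la L^{-3}\operatorname{Re}\langle\Psi_s,[H,B^*]\Psi_s\rangle$. We have
\[
[H,B^*]=\int\dd x\,\big(D^*Y-\xi^*[\Phi,B^*]+[\Phi,B]^*\xi\big),\qquad D=U^{-1}\xi-V .
\]
The two terms that diverge with $\Lambda$ combine through \eqref{ren}, and we get
\begin{multline*}
L^{-3}\langle\Psi_s,[H,B^*]\Psi_s\rangle=\big\langle\xi\Psi_s,(\la^{-1}Y+Y_J+R_\Phi)\Psi_s\big\rangle_*\\
-\langle V\Psi_s,Y\Psi_s\rangle_*+\big\langle[\Phi,B]\Psi_s,\xi\Psi_s\big\rangle_* .
\end{multline*}
Every function paired with $\xi\Psi_s$ is bounded uniformly in $\Lambda$. So we may replace $\xi\Psi_s$ by $\psi_s$, with an error that vanishes as $\Lambda\to\infty$.

The last term is then $\OO(\la^2)$, by Lemma \ref{comm}(iii) and \eqref{n}. The first term is $s[1]+s\la[J]+\OO(\la^2)$, by \eqref{charge}, \eqref{YY} and Lemma \ref{comm}(ii). Using also \eqref{VY}, we arrive at
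\[
e'(s)=2\la(s-1)[1]+2s\la^2[J-\Pi_V]+\OO(\la^3)+o_L,
\]
uniformly in $s$. By Lemma \ref{two}, $[J-\Pi_V]=F_\delta+o_L$. Integration over $s\in[0,1]$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By dominated convergence, $F_\delta\to F$ as $\delta\to0$. Proposition \ref{upper} therefore gives
\[
\limsup_{\la\to0}\la^{-2}(e_+-e_0+\la\rho_1\rho_2)\le F .
\]
For the lower bound take a ground state $\Psi$. If \eqref{hyp} fails there is nothing to prove. Otherwise we use \eqref{lowerb} and drop the non-negative sum. Letting $\la\to0$, then $\delta\to0$ and then $K\to\infty$, we obtain
\[
\liminf_{\la\to0}\la^{-2}(e_--e_0+\la\rho_1\rho_2)\ge F .
\]
Since $\la=-8\pi\aaa$, this is \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume $f=\phi^2$, with $\phi\in C_0^\infty$ real and vanishing near the Fermi sphere. Indeed $4f=(\phi_0+f)^2-(\phi_0-f)^2$ if $\phi_0=1$ on $\supp f$. Then $f\le C_fe_1$, and $\nu(k)=\|c_{k,1}\Psi\|^2$ on $\supp f$ for large $L$.

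By Theorem \ref{thm1}, ground states satisfy \eqref{hyp} for small $\la$. Comparing \eqref{lowerb} with the upper bound in \eqref{main}, we find
\[
\la^{-2}L^{-3}\sum_kf(k)\|(c_{k,1}-\gamma T_{k,1})\Psi\|^2\le C_f\big(K^{-1}+C_K\delta^{1/2}\big)+o(1)+o_L,
\]
where $o(1)\to0$ as $\la\to0$ at fixed $K$ and $\delta$. By Lemma \ref{TT} and the bound $\eps(\Psi)\le C_K\la^2$,
\[
L^{-3}\sum_kf(k)\|T_{k,1}\Psi\|^2=\int_\PP\big(f(p)+f(p')\big)\frac{W^2}{\EE_K^2}+o(1)+o_L .
\]
Where $f(p)+f(p')\ne0$, the denominator $\EE_K$ is bounded away from zero. So as $\delta\to0$ we may replace $W$ by $\Theta$. For $|k|\le K/2$ we have $\Theta=1$ and $\EE_K=\EE$, while the region $|k|>K/2$ contributes $\OO(K^{-1})$ by Lemma \ref{Klim}. The integral therefore tends to $\int_\PP(f(p)+f(p'))\EE^{-2}$ as $\delta\to0$ and then $K\to\infty$. Since $\gamma/\la\to1$, the triangle inequality concludes the proof.
\end{proof}

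\section*{Appendix}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

We first explain the choice \eqref{U}. Consider one particle of each species in $\R^3$, with zero total momentum. In the relative momentum $k$, the zero energy equation for \eqref{H} is
\[
2k^2\hat\psi(k)=w(k)^2\,\xi,\qquad \xi:=U\int\db k'\,w(k')^2\hat\psi(k').
\]
Its scattering solution is $\hat\psi=(2\pi)^3\delta(k)+\xi\,w^2/(2k^2)$. Substituting it into the definition of $\xi$ gives
\begin{equation}
\xi\Big(\frac1U-\int\db k\,\frac{w^4}{2k^2}\Big)=1,
\end{equation}
so $\xi=\la$ by \eqref{U}. At large distance $\psi\simeq1+\la/(8\pi|x|)=1-\aaa/|x|$, and for $\Lambda\to\infty$ this holds for all $x\neq0$.

This is the renormalisation described in the Appendix of \cite{CDFMT}, with a smooth cut-off on the one-particle momenta. For equal masses the parameter used there is $\alpha=-2\pi^2/\aaa$, so our regime is that of large positive $\alpha$.

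The following estimate was used to pass from sums to integrals uniformly in $\Lambda$.

\begin{lemma}[Lattice sums]\label{poisson}
Let $G\in C_0^\infty(\R^3)$ satisfy $|\partial^\beta G(k)|\le c\,(1+|k|)^{-6}$ for $|\beta|=4$. Then
\[
\Big|L^{-3}\sum_kG(k)-\int\db k\,G(k)\Big|\le CcL^{-4}.
\]
\end{lemma}

\begin{proof}
By Poisson summation, the difference is $\sum_{m\in\mathbb Z^3\setminus\{0\}}\int\db k\,G(k)e^{iLmk}$. After four integrations by parts, each term is at most $Cc|Lm|^{-4}$.
\end{proof}

\end{document}
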